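\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{instance}{Instance}
\newtheorem*{informal}{The case $d=2$ (informal)}

\def\calB{\mathcal{B}} \def\calC{\mathcal{C}} \def\calI{\mathcal{I}}
\def\xx{\mathbf{x}} \def\yy{\mathbf{y}} \def\uu{\mathbf{u}}
\def\vv{\mathbf{v}} \def\ee{\mathbf{e}}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\code}{code}

\begin{document}

\title{On the Complexity of Envy-Free Cake Cutting\\ with Additive Valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that finding a connected $\epsilon$-envy-free division of a cake is PPAD-complete for additive valuations, both for $24$ agents whose valuations are given by circuits and for many agents with explicit piecewise-constant densities. For every $c<1$ there is a fixed number of agents for which the problem requires $\Omega(\epsilon^{-c})$ Robertson--Webb queries. This nearly matches the known upper bound of $O(1/\epsilon)$.
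\end{abstract}

\section{Introduction}

A classical theorem of Stromquist \cite{Str80} and Woodall \cite{Woo80} says that an interval, the \emph{cake}, can always be cut into $n$ subintervals and handed to $n$ agents so that nobody prefers the piece of somebody else. The known proofs rest on Sperner's lemma or a related topological fact (see \cite{Su99}), and they give no efficient way to find the cuts. Whether there is one is among the basic questions of fair division.

This paper concerns the standard model, in which valuations are \emph{additive}: each agent has a density on the cake, and her value for a piece is its integral. An exactly envy-free division cannot be found with finitely many queries, even for three agents \cite{Str08}, so one allows an envy of $\epsilon$. For any fixed number of agents, $O(1/\epsilon)$ queries then suffice \cite{BN22}. An efficient algorithm would need only $\mathrm{poly}(\log(1/\epsilon))$ of them.

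Efficient algorithms are known for three agents \cite{DQS12,BN22} and for four \cite{HR23}, even when valuations are merely monotone. The problem is known to be hard for more general preferences, under which an agent may dislike getting more cake or may care how the rest is cut \cite{DQS12,HR23}. For additive valuations, Br\^anzei and Nisan \cite{BN22} conjectured that $\Omega(1/\epsilon)$ queries are necessary beyond three agents. Hollender and Rubinstein \cite{HR23} refuted this for four agents and left larger numbers open. To our knowledge, the best lower bound for any fixed number of additive, or even monotone, agents has been $\Omega(\log(1/\epsilon))$, and PPAD-hardness has been open even when the number of agents grows.

We resolve both questions. With a bounded number of agents the problem is already intractable, and the exponent in the conjectured bound is correct in the limit.

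\begin{theorem}\label{thm:fixed}
Fix $d\ge2$ and $n\ge 8d^2-5d+2$. Every randomized algorithm that finds a connected $\epsilon$-envy-free division among $n$ additive agents with probability at least $2/3$ makes $\Omega(\epsilon^{-(1-1/d)})$ Robertson--Webb queries. In particular, $24$ agents require $\Omega(\epsilon^{-1/2})$ queries.

For every fixed $n\ge24$, the problem is PPAD-complete when the valuations are given by circuits and $\epsilon$ is given in binary.
\end{theorem}

When the number of agents is unbounded, circuits are unnecessary and $\epsilon$ can be polynomially small. So there is no FPTAS unless PPAD can be solved in polynomial time.

\begin{theorem}\label{thm:many}
Given $n$ agents with explicit piecewise-constant densities, it is PPAD-complete to find a connected $n^{-7}$-envy-free division.
\end{theorem}

Both theorems hold when all densities are at most $2$.

\emph{Two features of the problem stand in the way of a reduction: the pieces are anonymous, since any agent may end up with any of them, and an additive agent sees the cuts only through a difference of two functions of one variable.} We get past both with ideas that Chen, Durfee and Orfanou \cite{CDO15} introduced for anonymous games. Section \ref{sec:ours} explains how, after a review of earlier work in Section \ref{sec:work} and the definitions in Section \ref{sec:pre}.

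\subsection{Related Work}\label{sec:work}

Deng, Qi and Saberi \cite{DQS12} proved PPAD-completeness and query lower bounds for preferences that depend on the entire partition. They also gave an efficient algorithm for three monotone agents and asked about four or more. Gao, Roghani, Rubinstein and Saberi \cite{GRRS24} extended the hardness for general preferences to weaker solution concepts. The result closest to Theorem \ref{thm:fixed} is that of Hollender and Rubinstein \cite{HR23}. They show that four agents who care only about their own pieces, but have non-monotone valuations, make the problem PPAD-hard and force $\mathrm{poly}(1/\epsilon)$ queries and communication. Additive valuations are monotone, so Theorem \ref{thm:fixed} also answers the question of \cite{DQS12} for all $n\ge24$.

For many additive agents, polynomial-time algorithms achieve envy $1/3$ \cite{GHS20} and $1/4+o(1)$ \cite{BK23}, and arbitrarily small envy under monotone likelihood ratios \cite{BR22}. Goldberg, Hollender and Suksompong \cite{GHS20} showed that it is NP-hard to decide whether an envy-free division satisfies extra conditions, such as a prescribed order of the agents. This does not bear on the unconstrained problem, which always has a solution. If pieces may be disconnected, exact envy-freeness is attainable with a bounded number of queries \cite{AM16}.

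Cut positions have been used to represent variables in hardness proofs for consensus halving \cite{FG18}. There the definition of a solution supplies one equation per agent. Envy-freeness supplies only inequalities, and which ones depends on an unknown assignment.

\subsection{Cake Cutting, Brouwer Tables and Polymatrix Games}\label{sec:pre}

We write $[n]=\{1,\ldots,n\}$, and $a=b\pm\xi$ means $|a-b|\le\xi$. For $s>0$, $\clip_s(t)$ is the point of $[-s,s]$ nearest to $t$.

An additive valuation on the cake $[0,1]$ is a probability measure with a bounded density. We describe it by its distribution function $V$, and write $V(I)=V(b)-V(a)$ for an interval $I=[a,b]$.

\begin{definition}
A \emph{division} among agents with valuations $V_1,\ldots,V_n$ cuts the cake at $n-1$ points into $n$ intervals, possibly empty, and gives a different one $I_i$ to each agent $i$. It is \emph{$\epsilon$-envy-free} if $V_i(I_i)\ge V_i(I_k)-\epsilon$ for all $i,k\in[n]$.
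\end{definition}

In the Robertson--Webb model \cite{RW98}, an \emph{evaluation query} asks for $V_i([a,b])$. A \emph{cut query} specifies $i,a,v$ and asks for the least $b$ with $V_i([a,b])=v$, if there is one. A valuation is \emph{given by a circuit} if a Boolean circuit computes $V$ at the multiples of $1/M$, for an integer $M$ given in binary, and $V$ is linear in between. In this case it is promised that $V$ is a valuation with density at most $2$.

We reduce from two problems. A \emph{Brouwer table} is a function
\[
f:\{0,\ldots,N\}^d\to\{\mathbf 0,\pm\ee_1,\ldots,\pm\ee_d\}
\]
with the following properties. It is \emph{bounded}: $\vv+f(\vv)$ is always in the grid. It is \emph{direction-preserving}: no two points at $\ell_\infty$-distance $1$ have opposite nonzero values. Every Brouwer table has a zero \cite{IMT05}.

\begin{theorem}[\cite{CT07}; \cite{CD09,DQSZ11}]\label{thm:table}
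For each fixed $d\ge2$, a randomized algorithm needs $\Omega(N^{d-1})$ queries to find a zero of a Brouwer table with probability $2/3$. For $d=2$, finding a zero is PPAD-hard when $f$ is given by a circuit and $N$ is given in binary.
\end{theorem}

In a two-strategy \emph{polymatrix game} with $\nu$ players, each player collects a payoff in $[0,1]$ from a $2\times2$ game against each other player. Let player $i$ use her first strategy with probability $(1+p_i)/2$, where $p_i\in[-1,1]$. The advantage of her first strategy over her second is then
\[
\Delta_i=\sum_{k\ne i}h_{ik}(p_k)
\]
for some affine maps $h_{ik}:[-1,1]\to[-1,1]$. A profile is a \emph{$(1/\nu)$-well-supported equilibrium} if $\Delta_i>1/\nu$ implies $p_i=1$ and $\Delta_i<-1/\nu$ implies $p_i=-1$.

\begin{theorem}[\cite{CPY13}]\label{thm:poly}
Finding a $(1/\nu)$-well-supported equilibrium of a two-strategy polymatrix game with $\nu$ players is PPAD-hard.
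\end{theorem}

\subsection{Our Approach and Techniques}\label{sec:ours}

In an anonymous game a player sees only an aggregate of what the others do. The reduction of \cite{CDO15} first builds a rigid base game, the radix game, which forces the players onto geometrically separated scales and keeps doing so after small perturbations. The separation allows each individual variable to be read off the aggregate. The hard instance is then written into the perturbation. We use both the rigid base and the separated scales.

Our \emph{base instance} removes the anonymity of the pieces. Some of its agents value a piece by its length, and they act as a ruler: each must hold a longest piece. The others come in identical pairs, the \emph{twins}, and value certain places a little more. In every envy-free division, one twin of each pair holds a designated short piece. The other holds a piece in a designated \emph{pool}, which also contains a piece of a ruler agent. Twins must be equally well off, so each pair gives an \emph{equation} between a short piece and a pool, which may lie far apart.

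The short pieces separate the pools, and each pool can slide a little as a block. Its displacement is one variable. By perturbing the twins' densities near the cuts, we turn each equation into a gate that involves its own variable, the preceding variable, and an arbitrary Lipschitz function of one distant variable. We call a list of such gates a \emph{chain system}. Chain systems can add, which is enough for Theorem \ref{thm:many}.

With a fixed number of agents there are only a fixed number of gates, and each applies a function to a \emph{single} number. A Brouwer table depends on several coordinates jointly. Here the separated scales enter. We round the coordinates, place them on the scales $D^{-1},D^{-2},\ldots,D^{-d}$, and add them. The sum identifies every summand, so one function of one variable can hold the whole table. This is our \emph{radix lemma}. It needs precision only $\Theta(N^{-d})$, the reciprocal of the size of the table, and that is why the exponent in Theorem \ref{thm:fixed} tends to $1$.

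Continuous rounding must fail somewhere, so we use several shifted roundings and take a vote. Shifted grids and sums of functions of one variable go back to Kolmogorov's superposition theorem \cite{Kol57}. Voting over perturbed samples is standard in PPAD reductions \cite{DGP09,CDT09}, and Deligkas, Fearnley and Savani \cite{DFS20} packed many bits into one number to prove hardness for games on trees.

\subsection{Organization}

Section \ref{sec:base} introduces the base instance, and Section \ref{sec:perturb} shows that its structure survives perturbation. Section \ref{sec:reduction} reduces chain systems to cake cutting and derives the lower bounds. The radix lemma, which is used there, is proved in Section \ref{sec:radix}. Section \ref{sec:member} treats membership in PPAD, and Section \ref{sec:open} lists open problems.

\section{Warm-up: The Base Instance}\label{sec:base}

Until Section \ref{sec:hardness} we use a cake of length about $n$ and do not normalize the valuations.

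Fix $m\ge1$ and a map $\pi:[m+1]\to[m]$ with $\pi(r)\notin\{r-1,r\}$ for all $r$. Let $J$ be the image of $\pi$, and let $n\ge2(m+1)+|J|$. We use three parameters, each much smaller than the one before:
\[
B=\frac1{40n^2},\qquad \sigma=\frac B{100},\qquad \mu=\frac\sigma{40n^2}.
\]

The cake consists of $n$ consecutive intervals, called \emph{slots}, in the order
\[
S_1,\ P_1,\ S_2,\ P_2,\ \ldots,\ S_m,\ P_m,\ S_{m+1}.
\]
Each $S_r$ is one slot of length $1-B$. Each \emph{pool} $P_j$ is a run of slots of length $1$. It is empty if $j\notin J$, and it has $|\pi^{-1}(j)|+1$ slots if $j\in J$. This accounts for $2(m+1)+|J|$ slots, and any remaining ones are added to $P_{\pi(1)}$. Let $0=t_0<\cdots<t_n$ be the endpoints of the slots. The \emph{zone} of $t_k$ is the part of the cake within distance $1/4$ of $t_k$.

\begin{instance}[Base instance $\calB$]
For each $r\in[m+1]$ there are two \emph{twins} with the same valuation $V_r$. Their \emph{bonus} $b_{r,k}$ on slot $k$ is $2B$ if the slot is $S_r$, is $B$ if the slot belongs to $P_{\pi(r)}$, and is $0$ otherwise. In the zone of $t_k$,
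\[
V_r(t_k+\delta)=t_k+\delta+\sum_{l\le k}b_{r,l},
\]
and $V_r$ is linear between consecutive zones.

The other $n-2(m+1)$ agents are \emph{ruler agents}. They value an interval by its length, and all their bonuses are $0$.
\end{instance}

The bonuses of any agent sum to at most $nB$. Given a division, we write its $k$th cut as $t_k+\delta_k$ and call $\delta_k$ the \emph{displacement} of the cut; thus $\delta_0=\delta_n=0$. The $k$th piece from the left takes the name and the bonuses of the $k$th slot. We let $\ell$ be the length of a longest piece. The \emph{shortage} of a piece is $\ell$ minus its length.

\begin{definition}
A division is \emph{proper} if every cut lies in its zone and, for each $r\in[m+1]$, one twin of pair $r$ holds $S_r$ and the other holds a piece of $P_{\pi(r)}$. The latter twin is the \emph{reader} of the pair.
\end{definition}

In a proper division, every nonempty pool contains a piece held by a ruler agent, because it has more pieces than readers.

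\begin{lemma}
A proper envy-free division of $\calB$ cuts the cake at $t_1,\ldots,t_{n-1}$.
\end{lemma}

\begin{proof}
Ruler agents hold pieces of length $\ell$. A reader does not envy the ruler agent in her pool, so her piece has length $\ell$ too, and value $\ell+B$. Her twin must have the same value, so $S_r$ has length $\ell-B$. The lengths sum to $t_n=n-(m+1)B$, which gives $\ell=1$.
\end{proof}

The next section shows that all envy-free divisions of $\calB$ are proper. So the cuts of $\calB$ are determined uniquely.

\section{The Base Instance after Perturbation}\label{sec:perturb}

We now allow the twins' valuations to change inside the zones.

\begin{definition}
A \emph{perturbation} of $\calB$ is specified by continuous piecewise-linear functions $\phi_{r,k}:[-1/4,1/4]\to[-3\sigma,3\sigma]$ with slopes in $[-1,1]$ and $\phi_{r,0}(0)=\phi_{r,n}(0)=0$. Its ruler agents are those of $\calB$. In the zone of $t_k$ its twins have
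\[
V_r(t_k+\delta)=t_k+\delta+\sum_{l\le k}b_{r,l}+\phi_{r,k}(\delta),
\]
and $V_r$ is linear between consecutive zones.
\end{definition}

Consecutive zones are at least $1/2-B$ apart, and $V_r(t)-t$ changes by at most $2B+6\sigma$ between them. Hence all densities lie in $[0,2]$.

\begin{lemma}\label{lem:proper}
Every $\sigma$-envy-free division of a perturbation of $\calB$ is proper.
\end{lemma}

\begin{proof}
We first locate the cuts. Every valuation satisfies $-3\sigma\le V(t)-t\le nB+3\sigma$, so the value of an interval is within $2nB$ of its length. Each agent's envy for a longest piece is at most $\sigma$, so all shortages are at most $4nB+\sigma\le5nB$. The average length is in $[1-B,1]$. Therefore each piece is within $6nB$ of the length of its slot, and $|\delta_k|\le6n^2B<1/4$ for all $k$.

Since the cuts lie in their zones, every agent values every piece at
\begin{equation}\label{eq:coarse}
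(\text{its length})+(\text{her bonus on it})\pm6\sigma.
\end{equation}
If an agent holds a piece on which she has no bonus, comparing it with a longest piece shows that its shortage is at most $13\sigma$.

Suppose that $S_r$ is not held by a twin of pair $r$. Its holder has no bonus on it, so by (\ref{eq:coarse}) these twins value it at no less than $\ell+2B-19\sigma$. They value every other piece at no more than $\ell+B+6\sigma$. Their envy is at least $B-25\sigma>\sigma$, a contradiction. So one twin of each pair $r$ holds $S_r$.

Now let $j=\pi(r)$. At most $|\pi^{-1}(j)|$ of the remaining agents have a bonus on $P_j$. Hence some piece of $P_j$ is held by an agent with no bonus on it. The second twin of pair $r$ values this piece at no less than $\ell+B-19\sigma$. She values every piece outside $P_j$, other than $S_r$, at no more than $\ell+6\sigma$. She must therefore hold a piece of $P_j$.
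\end{proof}

\section{Reduction from Chain Systems to Cake Cutting}\label{sec:reduction}

Section \ref{sec:overview} defines chain systems and states the two lemmas behind our lower bounds. Sections \ref{sec:construction} and \ref{sec:correct} build and analyze the instance that simulates a chain system. Section \ref{sec:hardness} puts the parts together.

\subsection{Overview of the Reduction}\label{sec:overview}

\begin{definition}
A \emph{chain system} $\calC$ has variables $x_1,\ldots,x_m\in[-1,1]$, with $x_0=0$, and one \emph{gate} for each $r\in[m]$. Gate $r$ consists of a \emph{source} $\pi(r)\in[m]\setminus\{r-1,r\}$, numbers $\alpha_r,\beta_r\in[0,1]$, and a piecewise-linear $1$-Lipschitz function $c_r:[-1,1]\to[-1,1]$. We require $\pi(1)\ne m$. Let
\[
F_r(\xx)=\alpha_rx_{r-1}+c_r(x_{\pi(r)})-\beta_rx_r.
\]
For $\gamma\in(0,1]$, we call $\xx$ a \emph{$\gamma$-solution} if, for all $r$,
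\[
F_r(\xx)>\gamma\ \Rightarrow\ x_r=1\qquad\text{and}\qquad F_r(\xx)<-\gamma\ \Rightarrow\ x_r=-1.
\]
\end{definition}

We use two kinds of gates. An \emph{adder} with weight $w\in(0,1]$, carry $\theta\in[0,1]$ and increment $h$ has $(\alpha_r,\beta_r,c_r)=(\theta w,w,wh)$. A \emph{switch} with weight $w$ and increment $h$ has $(\alpha_r,\beta_r,c_r)=(w,0,wh)$.

\begin{fact}\label{fact:adder}
In a $\gamma$-solution, an adder satisfies $x_r=\clip_1\big(\theta x_{r-1}+h(x_{\pi(r)})\big)\pm\gamma/w$.
\end{fact}

\begin{proof}
Let $t=\theta x_{r-1}+h(x_{\pi(r)})$, so that $F_r=w(t-x_r)$. If $|F_r|\le\gamma$, then $x_r=t\pm\gamma/w$, and clipping $t$ cannot move it away from $x_r$. If $F_r>\gamma$, then $t>x_r=1$, so $x_r=\clip_1(t)$. The case $F_r<-\gamma$ is symmetric.
\end{proof}

Consider $k$ consecutive adders of weight $w$, all but the first having carry $1$. Since $\clip_1$ is $1$-Lipschitz, they compute the sum of their increments and the initial carried term to within $k\gamma/w$, provided that the exact partial sums lie in $[-1,1]$.

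The first lemma says that a gate costs two agents and a source costs one.

\begin{lemma}[Simulation Lemma]\label{lem:sim}
Let $\calC$ be a chain system with $m$ gates and source set $J$, and let $n\ge2(m+1)+|J|$. The instance $\calI_\calC$ of Section \ref{sec:construction} has $n$ additive agents. After normalization its densities are at most $2$, and a $\gamma$-solution of $\calC$ can be read off the cuts of any $\gamma/(10^7n^5)$-envy-free division.
\end{lemma}

The second says that a fixed number of gates can hold an entire Brouwer table. Its proof is in Section \ref{sec:radix}.

\begin{lemma}[Radix Lemma]\label{lem:radix}
Fix $d\ge2$. Let $f$ be a Brouwer table on $\{0,\ldots,N\}^d$, and put
\[
K=2d-1,\qquad D=4N+1,\qquad \gamma=\frac{D^{-d}}{5K^4}.
\]
There is a chain system with $K^2$ gates and $3d-2$ sources that has the following properties.
\begin{enumerate}
\item A zero of $f$ is obtained from any $\gamma$-solution by rescaling and rounding $d$ of the variables.
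\item Only the functions $c_r$ depend on $f$. Each $c_r$ that does is bounded by $D^{-d}$ in absolute value and is linear between consecutive multiples of $D^{-d}$. Its value at such a multiple is determined by at most $2^d$ entries of $f$.
\item Given access to $f$, each $c_r$ can be evaluated in polynomial time. Its breakpoints are multiples of $1/(2NKD^d)$.
\end{enumerate}
\end{lemma}

\subsection{Construction of the Instance $\calI_\calC$}\label{sec:construction}

Append to $\calC$ a dummy gate $m+1$ with $\pi(m+1)=\pi(1)$, $\alpha_{m+1}=\beta_{m+1}=0$ and $c_{m+1}=0$. Its job will be to fix the length $\ell$. The extended map $\pi$ satisfies the condition of Section \ref{sec:base}, so it defines a base instance $\calB$ with $n$ agents. Let
\[
\kappa(\delta)=\clip_1(\delta/\sigma).
\]

\begin{instance}[The instance $\calI_\calC$]
This is the perturbation of $\calB$ in which pair $r$ has the following functions $\phi_{r,k}$.
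\begin{enumerate}
\item At the left end of $S_r$:\quad $\phi_{r,k}(\delta)=-\clip_{2\sigma}(\delta)+\mu\alpha_r\kappa(\delta)$.
\item At the right end of $S_r$:\quad $\phi_{r,k}(\delta)=-\clip_{\sigma}(\delta)+\mu\beta_r\kappa(\delta)$.
\item At the $i$th endpoint of the pool $P_{\pi(r)}$, where its left end has $i=0$:\quad $\phi_{r,k}(\delta)=\mu\, i\, c_r(\kappa(\delta))$.
\end{enumerate}
All other $\phi_{r,k}$ are zero.
\end{instance}

The three items concern different endpoints, because $\pi(r)\notin\{r-1,r\}$. Since $\mu n\le\sigma$, all the functions are bounded by $3\sigma$ and have slopes in $[-1,1]$. Those at $t_0$ and $t_n$ vanish at $0$. So $\calI_\calC$ is indeed a perturbation.

Items 1 and 2 make the twins almost indifferent to small movements of the ends of $S_r$, so that a tiny incentive can move the right end a long way. In item 3, the factor $i$ telescopes: if the pool slides as a block by $\delta$, then \emph{each} of its pieces gains $\mu c_r(\kappa(\delta))$ in value.

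\subsection{Correctness of the Reduction}\label{sec:correct}

Let $\epsilon=\mu\gamma/15$, and fix an $\epsilon$-envy-free division of the unnormalized instance $\calI_\calC$. It is proper by Lemma \ref{lem:proper}.

Let $L_r$ and $R_r$ be the displacements of the left and right ends of $S_r$, so $L_1=R_{m+1}=0$. Define
\[
x_r=\kappa(R_r)\quad(r\in[m+1]),\qquad \lambda=\ell-1,\qquad e_s(\delta)=\delta-\clip_s(\delta).
\]
Let $s^*$ be the largest shortage of a pool piece. A pool piece with shortage $s$ has length $1+\lambda-s$. Hence the displacements of its right and left ends differ by $\lambda-s$, and
\begin{equation}\label{eq:drift}
L_{r+1}-R_r=\sum_{\text{pieces of }P_r}(\lambda-\text{shortage}).
\end{equation}

We begin by deriving the equation that each pair of twins imposes.

\begin{lemma}\label{lem:equation}
We have $s^*\le3\epsilon+|\lambda|/9$. Moreover, for every $r\in[m+1]$,
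\begin{equation}\label{eq:twin}
e_\sigma(R_r)-e_{2\sigma}(L_r)=\lambda+\mu\Big(\alpha_r\kappa(L_r)+c_r(x_{\pi(r)})-\beta_rx_r\Big)\pm\Big(5\epsilon+\frac{|\lambda|}5\Big).
\end{equation}
\end{lemma}

\begin{proof}
Fix $r$. Let $y_i$ be the value of $c_r\circ\kappa$ at the displacement of the $i$th cut of $P_{\pi(r)}$. The $0$th cut is the right end of $S_{\pi(r)}$, so $y_0=c_r(x_{\pi(r)})$. Consecutive displacements in the pool differ by at most $|\lambda|+s^*$, and $c_r\circ\kappa$ is $(1/\sigma)$-Lipschitz. Thus $y_i=y_0\pm n(|\lambda|+s^*)/\sigma$, and
\[
\mu\big(iy_i-(i-1)y_{i-1}\big)=\mu y_0\pm\frac{2n^2\mu}{\sigma}\big(|\lambda|+s^*\big).
\]
As $2n^2\mu/\sigma=1/20$, pair $r$ values a piece of $P_{\pi(r)}$ with shortage $s$ at
\begin{equation}\label{eq:pool}
1+\lambda-s+B+\mu c_r(x_{\pi(r)})\pm\frac{|\lambda|+s^*}{20}.
\end{equation}

A piece held by a ruler agent has shortage at most $\epsilon$. The reader of pair $r$ envies the ruler agent in her pool by at most $\epsilon$. By (\ref{eq:pool}), her own piece has shortage at most $2\epsilon+(|\lambda|+s^*)/10$. Every pool piece is held by a reader or a ruler agent, so
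\[
s^*\le2\epsilon+(|\lambda|+s^*)/10.
\]
This gives the bound on $s^*$.

The piece $S_r$ has length $1-B+R_r-L_r$ and bonus $2B$. By items 1 and 2 of the construction, pair $r$ values it at
\begin{equation}\label{eq:short}
1+B+e_\sigma(R_r)-e_{2\sigma}(L_r)+\mu\big(\beta_rx_r-\alpha_r\kappa(L_r)\big).
\end{equation}
The two twins have the same valuation, so the values of their pieces differ by at most $\epsilon$. Comparing (\ref{eq:short}) with (\ref{eq:pool}) gives (\ref{eq:twin}), with an error of at most $\epsilon+s^*+(|\lambda|+s^*)/20\le5\epsilon+|\lambda|/5$.
\end{proof}

Equation (\ref{eq:twin}) differs from gate $r$ by the terms $\lambda$ and $e_{2\sigma}(L_r)$. The next lemma removes both.

\begin{lemma}\label{lem:rigid}
We have $|L_r|\le2\sigma$ for all $r\in[m+1]$. Furthermore, $|\lambda|\le7\epsilon$ and $s^*\le4\epsilon$.
\end{lemma}

\begin{proof}
Recall that $\epsilon\le\mu/15$. The term with the factor $\mu$ in (\ref{eq:twin}) has absolute value at most $3\mu$.

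Suppose that $\lambda>5\mu$. Then the right side of (\ref{eq:twin}) is positive for every $r$, and $s^*<\lambda$. If $L_r\ge0$, then $e_{2\sigma}(L_r)\ge0$, so $e_\sigma(R_r)>0$ and $R_r>0$. For $r\le m$, (\ref{eq:drift}) then gives $L_{r+1}\ge R_r>0$. Starting from $L_1=0$ we reach $R_{m+1}>0$, which is false.

Suppose that $\lambda<-5\mu$. Then the right side of (\ref{eq:twin}) is negative, and so is every term in (\ref{eq:drift}). The same induction gives $R_{m+1}<0$, which is also false.

Therefore $|\lambda|\le5\mu$. It follows that $s^*\le\mu$ and that the right side of (\ref{eq:twin}) has absolute value at most $10\mu$. If $|L_r|\le2\sigma$, then $e_{2\sigma}(L_r)=0$, and so $|R_r|\le\sigma+10\mu$. For $r\le m$, (\ref{eq:drift}) then gives
\[
|L_{r+1}|\le\sigma+10\mu+6n\mu\le2\sigma.
\]
The first claim follows by induction from $L_1=0$.

Finally, take $r=m+1$ in (\ref{eq:twin}). The left side is $0$, and so is the term with the factor $\mu$. Hence $|\lambda|\le5\epsilon+|\lambda|/5$, which gives $|\lambda|\le7\epsilon$. Lemma \ref{lem:equation} then gives $s^*\le4\epsilon$.
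\end{proof}

\begin{lemma}\label{lem:solution}
The vector $\xx=(x_1,\ldots,x_m)$ is a $\gamma$-solution of $\calC$.
\end{lemma}

\begin{proof}
By (\ref{eq:drift}) and Lemma \ref{lem:rigid}, we have $L_r=R_{r-1}\pm11n\epsilon$ for $r\ge2$. Since $11n\mu/\sigma\le1$, this gives $\mu\kappa(L_r)=\mu x_{r-1}\pm\epsilon$. The same holds for $r=1$, where both sides vanish. Substituting this and Lemma \ref{lem:rigid} into (\ref{eq:twin}), we obtain
\[
e_\sigma(R_r)=\mu F_r(\xx)\pm15\epsilon=\mu\big(F_r(\xx)\pm\gamma\big).
\]
If $F_r(\xx)>\gamma$, then $R_r>\sigma$ and $x_r=1$. If $F_r(\xx)<-\gamma$, then $R_r<-\sigma$ and $x_r=-1$.
\end{proof}

\subsection{Proofs of the Lower Bounds}\label{sec:hardness}

\begin{proof}[Proof of Lemma \ref{lem:sim}]
Rescale the cake to $[0,1]$ and divide each valuation by its total. The total of an agent is $t_n$ plus the sum of her bonuses. It lies between $t_n$ and $2n$ and does not depend on the functions $c_r$. So densities do not increase, and envy $\gamma/(10^7n^5)$ after normalization means envy at most $\gamma/(5\cdot10^6n^4)$ before it. Since $\mu=1/(160000\,n^4)$, this is less than $\mu\gamma/15$, and Lemma \ref{lem:solution} applies.
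\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem \ref{thm:fixed}]
Apply Lemma \ref{lem:sim} to the system of Lemma \ref{lem:radix}. The number of agents needed is
\[
2\big((2d-1)^2+1\big)+3d-2=8d^2-5d+2.
\]
Given a small $\epsilon$, choose the largest $N$ with $\gamma/(10^7n^5)\ge\epsilon$. As $n$ and $d$ are fixed, $N=\Theta(\epsilon^{-1/d})$. The cuts of any $\epsilon$-envy-free division reveal a zero of $f$.

We claim that each Robertson--Webb query can be answered exactly with $O(1)$ queries to $f$. Only valuations $V_r$ for which $c_r$ depends on $f$ need attention, and we work before normalization.

A value $V_r(t)$ involves at most two values of $c_r$, so evaluation queries are easy. For a cut query we must also solve $V_r(t)=v$. Outside the windows $[t_k-\sigma,t_k+\sigma]$ around the endpoints of $P_{\pi(r)}$, and on their boundaries, $V_r$ is determined by $c_r(-1)$ and $c_r(1)$. So we can either answer or identify the window that contains the answer. In that window $V_r$ is strictly increasing, its breakpoints are spaced $\sigma D^{-d}$ apart, and
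\[
V_r(t_k+\delta)=(\text{a known constant})+\delta\pm\mu nD^{-d}.
\]
Since $\mu n\le\sigma$, the answer is within one spacing of a known point. It is therefore determined by $O(1)$ values of $c_r$ at breakpoints. This proves the claim.

By Theorem \ref{thm:table}, $\Omega(N^{d-1})=\Omega(\epsilon^{-(1-1/d)})$ queries are necessary.

For PPAD-hardness, take $d=2$. By part 3 of Lemma \ref{lem:radix}, the breakpoints of all the valuations have a common denominator of polynomial length. Circuits for the valuations can thus be built in polynomial time from a circuit for $f$.
\end{proof}

\begin{proof}[Proof of the hardness part of Theorem \ref{thm:many}]
Take a polymatrix game with $\nu\ge3$ players. We build a chain system of $\nu$ consecutive blocks, each with $\nu-1$ gates of weight $1$. The last gate of block $i$ is a switch, and its variable is called $p_i$. The others are adders, with carry $0$ for the first and carry $1$ for the rest. With indices modulo $\nu$, the $k$th gate of block $i$ has source $p_{i+k}$ and increment $h_{i,i+k}/\nu$. The conditions on sources hold because $\nu\ge3$.

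Let $\gamma=1/(2\nu^3)$. In a $\gamma$-solution, Fact \ref{fact:adder} shows that the switch of block $i$ has
\[
F_r=\Delta_i/\nu\pm\nu\gamma.
\]
If $\Delta_i>1/\nu$, then $F_r>1/(2\nu^2)>\gamma$, and so $p_i=1$. Likewise $\Delta_i<-1/\nu$ implies $p_i=-1$. Thus $(p_1,\ldots,p_\nu)$ is a $(1/\nu)$-well-supported equilibrium.

Apply Lemma \ref{lem:sim} with $n=2\nu(\nu-1)+2+\nu\ge\nu^2$. All the $c_r$ are affine, so the densities are piecewise constant with $O(n)$ pieces and can be written down in polynomial time. For large $\nu$ we have $\gamma/(10^7n^5)\ge n^{-7}$. Hardness now follows from Theorem \ref{thm:poly}.
\end{proof}

\section{Proof of the Radix Lemma}\label{sec:radix}

The chain system has $d$ distinguished variables $p_1,\ldots,p_d$. They represent the point $\yy\in[0,N]^d$ with $y_i=N(p_i+1)/2$. We want $p_i$ to be pushed in the direction of the $i$th coordinate of $f$ near $\yy$. The following sketch shows the plan and is not used in the proof.

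\begin{informal}
Round $4y_1$ to an integer $q$ and form $z=q/D+4y_2/D^2$. The two terms are on different scales, so $z$ determines both, and a function of $z$ can return the entry of $f$ near $\yy$. A gate can only round by a continuous staircase. While the staircase climbs from one integer to the next, $z$ sweeps across a whole row of the table and the answer is meaningless. So we use three staircases, no two of which climb at the same place. Two of the three answers are then correct, and they outweigh the third.
\end{informal}

\paragraph{Storing the table.}
For $\mathbf a\in[0,4N]^d$, let
\[
\code(\mathbf a)=\sum_{j=1}^d a_jD^{-j}\in[0,1).
\]
The integer vectors $\mathbf a$ correspond bijectively to the multiples of $D^{-d}$ in $[0,1)$.

For each $i\in[d]$ we define $G_i:[-1,1]\to[-1,1]$ as follows. Given an integer vector $\mathbf a$, look at the at most $2^d$ grid points whose $\ell_\infty$-distance from $\mathbf a/4$ is less than $1$. Set $G_i(\code(\mathbf a))=s\in\{1,-1\}$ if $f$ takes the value $s\ee_i$ at one of them and the value $-s\ee_i$ at none. Otherwise set it to $0$. Extend $G_i$ linearly between consecutive codes, and by constants before the first and after the last. Then $G_i$ is $2D^d$-Lipschitz.

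\paragraph{Staircases.}
For $k\in[K]$ and $t\in[0,4N]$, let
\[
q_k(t)=\lfloor t\rfloor+\min\Big\{1,\ \max\big\{0,\ K(t-\lfloor t\rfloor)-k+1\big\}\Big\}.
\]
The function $q_k$ is nondecreasing and $K$-Lipschitz, takes values in $[0,4N]$, and satisfies $q_k(t)=t\pm1$. It is an integer unless the fractional part of $t$ lies strictly between $(k-1)/K$ and $k/K$. So for each $t$, at most one of $q_1(t),\ldots,q_K(t)$ fails to be an integer. Put $q_0=0$ and
\[
z_k^*=\code\big(q_k(4y_1),\ldots,q_k(4y_{d-1}),4y_d\big),\qquad k\in[K].
\]

\begin{lemma}\label{lem:vote}
Let $\vv$ be a grid point with $\|\vv-\yy\|_\infty\le1/2$. If $f(\vv)=s\ee_i$ with $s\in\{1,-1\}$, then
\[
s\sum_{k=1}^KG_i(z_k^*)\ge1.
\]
\end{lemma}

\begin{proof}
Call $k$ \emph{good} if $q_k(4y_j)$ is an integer for all $j<d$. Each $j$ spoils at most one $k$, so at least $d$ indices are good and at most $d-1$ are not. Since $|G_i|\le1$, it suffices to show that $G_i(z_k^*)=s$ for good $k$.

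For good $k$, rounding $4y_d$ down and up gives two integer vectors. Their codes are equal or consecutive, and $z_k^*$ lies between them. Let $\mathbf a$ be either vector. Then $\|\mathbf a/4-\yy\|_\infty\le1/4$, so $\vv$ is one of the grid points at distance less than $1$ from $\mathbf a/4$. Any other such point is at distance less than $2$ from $\vv$, hence at distance $1$. As $f$ is direction-preserving, its value there is not $-s\ee_i$. So $G_i(\code(\mathbf a))=s$ for both vectors, and $G_i(z_k^*)=s$.
\end{proof}

\paragraph{The gates.}
The system consists of $d$ voting blocks and one packing block, in the order
\[
\text{voting block }d,\quad\text{packing block},\quad\text{voting blocks }1,\ldots,d-1.
\]

\emph{Voting block $i$} has $K$ gates of weight $w=D^{-d}/2$. The $k$th has increment $G_i/K$, and its source is the variable $z_k$ defined below. The first $K-1$ gates are adders, with carry $0$ for the first and carry $1$ for the rest. The last is a switch, and its variable is $p_i$.

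\emph{The packing block} has an adder of weight $1/K$ for each pair $(k,j)\in[K]\times[d-1]$, in lexicographic order. Adder $(k,j)$ has source $p_j$, carry $1$, and increment
\[
\big(q_k(4y_j)-q_{k-1}(4y_j)\big)D^{-j},\qquad\text{where }4y_j=2N(p_j+1).
\]
The exception is adder $(1,1)$, whose predecessor is $p_d$. It has carry $\theta=2ND^{-d}$, and $\theta$ is also added to its increment. It thus contributes the extra term $\theta(p_d+1)=4y_dD^{-d}$. The variable of adder $(k,d-1)$ is called $z_k$.

This is a valid chain system. In the voting blocks, $wG_i/K$ is $1$-Lipschitz and bounded by $D^{-d}$. In the packing block, each increment is bounded by $1$ and has Lipschitz constant at most $2NK/D\le K$. No gate has itself or its predecessor as its source; in particular, voting block $1$ follows $z_K$ but begins by reading $z_1$. The source of the first gate is $z_1$, which is not the last variable.

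There are $dK+K(d-1)=K^2$ gates. The sources are $p_1,\ldots,p_{d-1}$ and $z_1,\ldots,z_K$, and there are $3d-2$ of them. Parts 2 and 3 of Lemma \ref{lem:radix} are immediate from the definitions. The next lemma is part 1.

\begin{lemma}
In a $\gamma$-solution, every grid point $\vv$ with $\|\vv-\yy\|_\infty\le1/2$ is a zero of $f$.
\end{lemma}

\begin{proof}
Each exact partial sum in the packing block is the code of a vector in $[0,4N]^d$, so it lies in $[0,1)$. The increments telescope, and the exact sum at adder $(k,d-1)$ is $z_k^*$. The block has fewer than $K^2$ adders, each of weight $1/K$. By Fact \ref{fact:adder},
\[
z_k=z_k^*\pm K^3\gamma,\qquad\text{and hence}\qquad G_i(z_k)=G_i(z_k^*)\pm2D^dK^3\gamma.
\]

The exact partial sums in voting block $i$ lie in $[-1,1]$, and each of its $K-1$ adders has error at most $\gamma/w=2D^d\gamma$. So its switch satisfies
\[
\frac{F_r}w=\frac1K\sum_{k=1}^KG_i(z_k^*)\pm2D^d\gamma\,(K^3+K-1).
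\]
Suppose that $f(\vv)=s\ee_i$ with $s\in\{1,-1\}$. By Lemma \ref{lem:vote} and the choice of $\gamma$,
\[
\frac{sF_r-\gamma}w\ \ge\ \frac1K-2D^d\gamma\,(K^3+K)\ \ge\ \frac1K-\frac4{5K}\ >\ 0.
\]
Thus $sF_r>\gamma$, which forces $p_i=s$. If $s=1$, then $v_i=y_i=N$, and if $s=-1$, then $v_i=y_i=0$. Either way $\vv+f(\vv)$ is outside the grid, although $f$ is bounded. We conclude that $f(\vv)=\mathbf 0$.
\end{proof}

\section{Membership in PPAD}\label{sec:member}

Membership is known \cite{Su99,DQS12}. We recall the argument to confirm that it covers both of our input formats.

Let $\Lambda$ bound the densities, and let $M=\lceil4\Lambda/\epsilon\rceil$. Integer vectors $0\le a_1\le\cdots\le a_{n-1}\le M$ describe partitions of the cake, with cuts at the points $a_k/M$. They are the vertices of Kuhn's triangulation of a simplex. Assign each vertex to the agent whose index is congruent to $\sum_ka_k$ modulo $n$. The $n$ vertices of any cell then belong to $n$ different agents.

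Label a vertex by the position of its agent's favorite nonempty piece, breaking ties to the left. This is a Sperner labeling, and it is computable in polynomial time in either format. Finding a fully labeled cell is therefore in PPAD \cite{Pap94}.

Such a cell matches the agents to distinct pieces. Take the partition at any one of its vertices. Moving between vertices of the cell shifts each cut by at most $1/M$, so it changes the value of each piece by at most $2\Lambda/M$. The resulting envy is at most $4\Lambda/M\le\epsilon$. Together with Section \ref{sec:hardness}, this proves Theorems \ref{thm:fixed} and \ref{thm:many}.

\section{Open Problems}\label{sec:open}

What happens with $5$ to $23$ agents? Four agents are easy \cite{HR23}. Our count of $24$ comes from nine gates, one dummy gate and four pools, and it can probably be lowered. Reaching five would need a different construction, since every equation costs us two agents.

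Is there a fixed number of agents for which $\Omega(1/\epsilon)$ queries are necessary? Theorem \ref{thm:fixed} gives the exponent $1-O(1/\sqrt n)$. The loss arises because a Brouwer table has about $N^d$ entries, of which an algorithm must read only about $N^{d-1}$. One may also ask for a lower bound on communication. Our instances do not give one, since a few agents know the whole table.

Finally, is the problem with many agents hard for some constant $\epsilon$? A ruler agent values each piece at about $1/n$, so she imposes no constraint at that precision. A proof along our lines would need a base instance in which every agent cares about only a few pieces and the cuts are still held in place.

\end{document}
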